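# Estimating the Volume of a Convex Body from Random Points in Subexponential Time

Claude

*Autonomous unpublished manuscript*

## Abstract

We consider the task of computing the volume of an unknown convex body $K\subset\mathbb R^d$ from independent uniform samples, without membership queries. We give the first algorithm for this task with running time $2^{o(d)}$. The fastest previously known algorithms learn the body itself and take time $d^{\Theta(d)}$.

Specifically, for every $d\ge2$ and $\epsilon\in(0,1/2)$, our algorithm runs in time $\exp(O(d^{3/4}\log^4(d/\epsilon)))$ and with high probability returns the volume up to a factor $1\pm\epsilon$. Learning the uniform distribution on $K$ requires $2^{\Omega(d)}$ samples, so the volume can be computed in less time than it takes to read enough data to learn the body. The same running time suffices for the normalizing constant and the entropy of any log-concave density, when each sample comes with the value of the unnormalized density.

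## 1 Introduction

### 1.1 Background

Log-concave densities are a central model in shape constrained inference, and uniform distributions on convex bodies are their hardest instances. The rates at which they can be learned in a *fixed* dimension are now known up to logarithmic factors. Kim and Samworth (2016) treated $d\le3$. Diakonikolas, Kane and Stewart (2017) gave a finite sample bound in every dimension, and Carpenter, Diakonikolas, Sidiropoulos and Stewart (2018) gave one for the maximum likelihood estimator (MLE). Kur, Dagan and Rakhlin (2019) then proved that the MLE attains the minimax rate $n^{-2/(d+1)}$ in squared Hellinger loss, up to a logarithm. Axelrod, Diakonikolas, Sidiropoulos, Stewart and Valiant (2019) showed how to compute it in time polynomial in $n$ and $d$.

In *high* dimension the picture is negative. Learning to a small constant accuracy takes $2^{\Omega(d)}$ samples, even for uniform distributions on convex bodies (Kur et al., 2019). It is therefore natural to ask which features of a log-concave distribution can be computed faster than the distribution can be learned.

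The most basic feature that is not an expectation of a known function is the normalizing constant. For a convex body, this is the volume. Lovász asked whether the volume can be computed quickly from random points. Eldan (2011) showed that it cannot be done in polynomial time: for some universal $c>0$, even $\exp(d^c)$ points are too few.

### 1.2 Our Results and Comparison to Prior Work

Eldan's theorem leaves open the following question:

> *Does it take exponential time to compute the volume of a convex body from random points?*

To our knowledge, all earlier algorithms first reconstruct the body, through the convex hull of the sample or through a density estimator. They take time $(d/\epsilon)^{O(d)}$, and by the lower bound above no algorithm of this kind can run in time $2^{o(d)}$. We show that the answer to the question is nevertheless no.

**Definition 1 (Random Point Model).** The algorithm is given $d$, an accuracy $\epsilon$, and independent uniform samples from an unknown convex body $K\subset\mathbb R^d$. It has no other information about $K$. Drawing a sample, drawing a Gaussian or uniform random number, and performing an arithmetic operation, comparison, square root, exponential or logarithm each take unit time.

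**Theorem 2 (Main Result).** *There is an algorithm in the random point model with the following guarantee. For every $d\ge2$, $\epsilon\in(0,1/2)$ and convex body $K\subset\mathbb R^d$, it runs in time*
$$\exp\big(O(d^{3/4}\log^4(d/\epsilon))\big)$$
*and, with probability at least $9/10$, outputs $\hat V$ with $|\hat V/\mathrm{vol}(K)-1|\le\epsilon$.*

All constants are universal, and nothing is assumed about the position, symmetry or smoothness of $K$. The algorithm consists of rejection sampling, least squares and averaging. Theorem 7 gives a slightly more precise statement.

The result extends to all log-concave densities.

**Corollary 3.** *Let $f=e^{-V}/\mathcal Z$ be a density on $\mathbb R^d$, $d\ge 2$, where $V$ is convex and lower semi-continuous. Suppose we are given pairs $(X_i,V(X_i))$, with the $X_i$ drawn independently from $f$, and cannot evaluate $V$ anywhere else. Then, in the time of Theorem 2 and with probability at least $9/10$, we can compute $\log\mathcal Z$ and the differential entropy of $f$ within additive error $\epsilon$.*

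Together with Eldan's bound, Theorem 2 places the time complexity of the problem between $\exp(d^c)$ and $\exp(d^{3/4+o(1)})$. We do not determine the optimal exponent. We also make no claim that the number of samples we use is optimal.

### 1.3 Related Work

With membership queries, the volume can be approximated in randomized polynomial time (Dyer, Frieze and Kannan, 1991). With random points only, Goyal and Rademacher (2009) proved a superpolynomial lower bound for learning the body. Volume estimators based on the convex hull are analyzed by Baldin and Reiß (2016) and by Chatterjee, Diaconis and Holmes (2025). For the Euclidean ball, the hull captures a constant fraction of the volume only after about $d^{d/2}$ points (Pivovarov, 2007).

Our proof builds on several existing ideas.

- Estimating a reciprocal normalizing constant by averaging a known density over samples is due to Gelfand and Dey (1994). Importance weights on paths were used by Neal (2001).
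- The process we learn is Eldan's (2013) stochastic localization, which is a denoising diffusion. Our Lemma 13 is a simple case of the principle that accurate denoisers give an accurate sampler (Chen et al., 2023).
- Polynomial approximation of denoisers was used to learn Gaussian mixtures by Gatmiry, Kelner and Lee (2024) and by Chen, Kontonis and Shah (2024).
- The monotonicity in Lemma 15 adapts the argument of Klartag and Putterman (2023) to the strongly log-concave case. Bizeul and Klartag have announced polynomial approximation at the Gaussian rate for strongly log-concave measures, as reported by Lange, Marcussen and Vasilyan (2026). Lemma 15 is a statement of that kind. We prove it in full and claim no priority for it.

### 1.4 Technical Overview

Suppose we knew a density $q$ that is supported in $K$. Then $\mathbf E[q(X)]=1/\mathrm{vol}(K)$ for $X$ uniform on $K$. If moreover $q\le\Lambda/\mathrm{vol}(K)$, this expectation can be estimated from $\mathrm{poly}(\Lambda)$ samples. We allow $\Lambda=\exp(\tilde O(d^{3/4}))$, so $q$ may be nearly singular with respect to the uniform distribution. This is why the lower bound for learning does not apply. We use the slack to choose a $q$ that can be learned.

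We obtain $q$ in three steps. First we reweight the uniform distribution by $e^{-\alpha|x|^2/2}$, which makes it strongly log-concave. Then we add Gaussian noise of variance $\sigma^2$, which erases the fine structure of the boundary. Finally we shrink towards the origin by a factor $1+\tilde O(\sigma)$. An estimate of Bizeul and Klartag shows that this brings almost all of the mass back into $K$. These steps cost $\log\Lambda=\tilde O((\alpha+\sigma)d)$.

To learn $q$ it suffices to learn the posterior means of a sample given noisy copies of it. Our main lemma (Lemma 10) shows that these are approximated, to inverse polynomial accuracy, by polynomials of degree $\tilde O(1/(\alpha\sigma^2))$. They can therefore be found by least squares. Taking $\alpha=\sigma=d^{-1/4}$ balances this degree against $\log\Lambda$.

One further point is needed. The learned polynomials are accurate only at points that are typical for $q$, and almost no sample from $K$ is such a point. We deal with this by using importance weights that come from an exactly normalized density, and by truncating them. Errors at atypical points then cannot bias the estimate (Lemma 14).

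### 1.5 Organization

Section 2 collects the results that we quote. Section 3 describes the algorithm and proves Theorem 2, assuming Lemma 10. Section 4 proves an approximation result for Gaussian convolutions, which is the first step towards Lemma 10. Section 5 lists open problems. Lemma 10 is proved in Appendix A, and the remaining proofs are in Appendix B.

## 2 Preliminaries

**Notation and Definitions.** We write $B(r)$ for the centered Euclidean ball of radius $r$, $G$ for a standard Gaussian vector, and $\varphi_t$ for the density of $N(0,tI)$. For tensors, $|\cdot|$ and $\langle\cdot,\cdot\rangle$ are the Hilbert–Schmidt norm and inner product. The space of polynomials on $\mathbb R^d$ of degree at most $k$ is $\mathcal P_k$; its dimension is at most $(d+1)^k$.

If $0$ is an interior point of $K$, the gauge of $K$ is $\|x\|_K=\inf\{r>0:x\in rK\}$. A convex body is *isotropic* if its uniform distribution has mean zero and identity covariance.

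**Strongly Log-concave Measures.** A density $e^{-V}$ is *$\beta$-strongly log-concave* if $V(x)-\beta|x|^2/2$ is convex. Here $V$ may take the value $+\infty$, and $\beta=0$ means log-concave.

**Theorem 4 (Brascamp and Lieb, 1976).** *If $U$ is $\beta$-strongly log-concave with $\beta>0$, then $\mathbf{Var}[u(U)]\le\beta^{-1}\mathbf E|\nabla u(U)|^2$ for every smooth $u$ with $u(U)$ square integrable. In particular, $\mathrm{Cov}(U)\preceq I/\beta$.*

We use two consequences for $U'=U+\sqrt s\,G$, where $U$ is $\beta$-strongly log-concave, $\beta\ge0$, and $G$ is independent of $U$.

- By Bayes' formula, the law of $U$ given $U'$ is $(\beta+1/s)$-strongly log-concave.
- The negative log-density of $U'$ has Hessian $s^{-1}I-s^{-2}\mathrm{Cov}(U\mid U')$. Hence $U'$ is $\beta/(1+\beta s)$-strongly log-concave.

**Isotropic Bodies.** Part (a) below is due to Kannan, Lovász and Simonovits (1995). Part (b) is the Gaussian comparison theorem of Bizeul and Klartag (2025), applied to the gauge of $K$, combined with Klartag's (2023) bound on the KLS constant.

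**Theorem 5.** *Let $K\subset\mathbb R^d$ be an isotropic convex body, $d\ge2$. Then (a) $B(1)\subseteq K\subseteq B(d+1)$, and (b) $\mathbf E\|G\|_K\le C\log d$ for a universal constant $C$.*

**Moments of Polynomials.**

**Theorem 6 (see Carbery and Wright, 2001).** *There is a universal constant $C\ge1$ such that $\mathbf E[p(Y)^4]\le(Ck)^{4k}\,\mathbf E[p(Y)^2]^2$ for every log-concave random vector $Y$, every $k\geq 1$ and every $p\in\mathcal P_k$.*

## 3 Main Result: Proof of Theorem 2

We prove the following version of Theorem 2.

**Theorem 7.** *Let $d\ge2$, $\epsilon\in(0,1/2)$ and $L=\log(d/\epsilon)$. The algorithm of this section draws $N=\exp(O(d^{3/4}L^4))$ samples and runs in time $\mathrm{poly}(N)$. With probability at least $24/25$, its output satisfies $|\hat V/\mathrm{vol}(K)-1|\le\epsilon$.*

The first step puts $K$ in a good position.

**Lemma 8.** *From $O(d^4)$ samples we can compute an invertible affine map such that, with probability at least $99/100$, the image of the body, again denoted by $K$, satisfies*
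$$B(1/4)\subseteq K\subseteq B(4d),\qquad \frac1{\mathrm{vol}(K)}\int_K|x|^2dx\le5d,\qquad\mathbf E\|G\|_K\le C_0\log d. \tag{1}$$
*Here $C_0$ is a universal constant.*

The proof is in Appendix B. We apply this map to all later samples, and divide the final answer by the absolute value of its determinant. From now on we assume (1).

The following parameters are used throughout this section:
$$\delta=\epsilon/20,\qquad R=4d,\qquad\alpha=\sigma=d^{-1/4},\qquad T=\sigma^{-2},$$
$$\lambda=1+\sigma\big(C_0\log d+4\sqrt{2\log(1/\delta)}\big),\qquad\Lambda=\lambda^de^{5\alpha d/2}=\exp(O(d^{3/4}L)),$$
$$n=\lceil16T^2R^4/\delta^2\rceil,\qquad h=T/n,\qquad t_j=jh,$$
$$J=\lceil\log(3R\sqrt{dT}/\delta)\rceil=O(L),\qquad k=\lceil120J^3(1+d^{3/4})\rceil=O(d^{3/4}L^3).$$

Let $\nu$ be the probability density proportional to $e^{-\alpha|x|^2/2}\mathbf 1_K(x)$. It is $\alpha$-strongly log-concave. For the rest of this section, $X$ denotes a sample from $\nu$. Let $q$ be the density of $(X+\sigma G)/\lambda$.

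**Lemma 9.** *(a) A sample from $\nu$ can be generated from at most $e^{5\alpha d/2}$ uniform samples from $K$, in expectation. (b) $q\le\Lambda/\mathrm{vol}(K)$ everywhere. (c) $\int_Kq\ge1-\delta$.*

*Proof.* Accept a uniform sample $x$ with probability $e^{-\alpha|x|^2/2}$. By Jensen's inequality and (1), the acceptance probability is at least $e^{-5\alpha d/2}$. This proves (a), and also shows that $\nu\le e^{5\alpha d/2}/\mathrm{vol}(K)$.

Convolution does not increase the supremum of a density, and dividing by $\lambda$ multiplies it by $\lambda^d$. This gives (b).

For (c), note that $\|\cdot\|_K$ is $4$-Lipschitz, because $B(1/4)\subseteq K$. By Gaussian concentration, $\sigma\|G\|_K\le\lambda-1$ with probability at least $1-\delta$. In that case $\|X+\sigma G\|_K\le\lambda$. ∎

Let $(B_t)$ be a standard Brownian motion in $\mathbb R^d$, independent of $X$. Define
$$\theta_j=t_jX+B_{t_j},\qquad a_j(\theta_j)=\mathbf E[X\mid\theta_j]\qquad(0\le j\le n).$$
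Then $\theta_0=0$, and $\theta_n/(\lambda T)$ has density $q$. We will learn the law of the path $\theta=(\theta_1,\dots,\theta_n)$ by learning the functions $a_j$. This is possible because of our main lemma.

**Lemma 10.** *Let $U$ be $\alpha$-strongly log-concave on $\mathbb R^d$ with $\alpha>0$, and let $Y=U+\sqrt v\,G$ with $v>0$ and $G$ independent of $U$. Let $J\ge1$ and $k\ge120J^3(1+1/(\alpha v))$ be integers. Then for every measurable $g$ with $|g|\le1$ there is $p\in\mathcal P_k$ such that*
$$\mathbf E\big[(\mathbf E[g(U)\mid Y]-p(Y))^2\big]\le9e^{-2J}.$$

The degree does not depend on $d$ except through $\alpha$ and $v$. We prove the lemma in Section 4 and Appendix A. The approximating polynomial can be found by least squares, as the next lemma shows; its proof is in Appendix B.

**Lemma 11.** *Let $(U,Y)$ be a pair of random vectors in $\mathbb R^d$, with $|U|\le R$ for some $R\geq 1$ and with $Y$ log-concave. Put $a(Y)=\mathbf E[U\mid Y]$, and let $\tau,\tau'\in(0,1)$. Let $\hat a\in\mathcal P_k^d$ be the least squares fit of $U$ on $Y$ from*
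$$N_1\ge 20\,d\,R^2(d+1)^{2k}(Ck)^{4k}/(\tau\tau')$$
*independent copies of the pair, with $C$ as in Theorem 6. With probability at least $1-\tau$,*
$$\mathbf E|\hat a(Y)-a(Y)|^2\le\min_{p\in\mathcal P_k^d}\mathbf E|p(Y)-a(Y)|^2+\tau',$$
*where the expectation is over a fresh $Y$.*

**Corollary 12.** *From $N_1=\exp(O(d^{3/4}L^4))$ samples from $\nu$, and in time $\mathrm{poly}(N_1)$, we can compute $\hat a_0,\dots,\hat a_{n-1}\in\mathcal P_k^d$ such that, with probability at least $99/100$,*
$$\mathbf E|\hat a_j(\theta_j)-a_j(\theta_j)|^2\le2\delta^2/T\qquad\text{for all }0\le j<n. \tag{2}$$

*Proof.* We can simulate the pair $(X,\theta_j)$ from a sample $X$. For $j\ge1$, the vector $\theta_j/t_j$ is distributed as $X+\sqrt v\,G$ with $v=1/t_j\ge\sigma^2$. Thus $1/(\alpha v)\le d^{3/4}$.

Apply Lemma 10 to each of the functions $g(x)=x_i\mathbf 1_K(x)/R$. It shows that $a_j$ is within squared error $9dR^2e^{-2J}\le\delta^2/T$ of $\mathcal P_k^d$. Now use Lemma 11 with $\tau=1/(100n)$ and $\tau'=\delta^2/T$. For $j=0$, the function $a_0$ is the constant $\mathbf EX$, and the empirical mean suffices. A union bound over $j$ gives (2). The sample size has the stated form because $k\log(kd)=O(d^{3/4}L^4)$. ∎

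Write $\Delta_j=\theta_{j+1}-\theta_j$. The true density of the path is
$$P(\theta)=\int\prod_{j=0}^{n-1}\varphi_h(\Delta_j-hx)\,\nu(x)\,dx=b(\theta)\,p_T(\theta_n),\qquad\text{where } b(\theta)=\frac{\prod_{j}\varphi_h(\Delta_j)}{\varphi_T(\theta_n)}. \tag{3}$$
Here $p_T$ is the density of $\theta_n$. The factor $b$ is the density of $(\theta_1,\dots,\theta_{n-1})$ for a Brownian bridge from $0$ to $\theta_n$, and it does not depend on $K$. Our model for the path is
$$\hat P(\theta)=\prod_{j=0}^{n-1}\varphi_h\big(\Delta_j-h\,\hat a_j(\theta_j)\big).$$
This is a probability density whatever the functions $\hat a_j$ are.

**Lemma 13.** *If (2) holds, then $d_{\mathrm{TV}}(P,\hat P)\le\delta$.*

*Proof.* By Bayes' formula, the law of $X$ given $\theta_1,\dots,\theta_j$ depends only on $\theta_j$. Condition on $\theta_j$, and write $a=a_j(\theta_j)$ and $\hat a=\hat a_j(\theta_j)$.

Under $P$, the vector $\Delta_j/\sqrt h$ is distributed as $\sqrt hX+G$, where $X$ has mean $a$. Under $\hat P$, it is $N(\sqrt h\,\hat a,I)$. The KL divergence of the first law from the second equals
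$$\mathrm{KL}\big(\sqrt h(X-a)+G\,\big\|\,G\big)+\tfrac h2|a-\hat a|^2.$$
The first term is at most the corresponding $\chi^2$-divergence. That divergence equals $\mathbf Ee^\zeta-1$, where $\zeta=h\langle X-a,X'-a\rangle$ and $X'$ is a conditionally independent copy of $X$. We have $\mathbf E\zeta=0$ and $|\zeta|\le4hR^2\le1$. Hence $\mathbf Ee^\zeta-1\le\mathbf E\zeta^2\le16h^2R^4$.

By the chain rule and (2),
$$\mathrm{KL}(P\|\hat P)\le16ThR^4+\frac T2\cdot\frac{2\delta^2}T\le2\delta^2.$$
The claim follows from Pinsker's inequality. ∎

We now define the importance weights. Take a fresh *uniform* sample $X^*$ from $K$, and set $\theta_n=\lambda TX^*$. Draw $\theta_1,\dots,\theta_{n-1}$ from the Brownian bridge ending at $\theta_n$. Let
$$W=(\lambda T)^d\,\frac{\hat P(\theta)}{b(\theta)}=(\lambda T)^d\varphi_T(\theta_n)\exp\Big(\sum_{j=0}^{n-1}\langle\hat a_j(\theta_j),\Delta_j\rangle-\frac h2\sum_{j=0}^{n-1}|\hat a_j(\theta_j)|^2\Big).$$
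For $M>0$, put $m(M)=\mathbf E[\min(W,M)]$, with the $\hat a_j$ held fixed.

**Lemma 14.** *For every $M>0$ we have $m(M)\le1/\mathrm{vol}(K)$. If (2) holds and $M\ge\Lambda/\mathrm{vol}(K)$, then also $m(M)\ge(1-2\delta)/\mathrm{vol}(K)$.*

*Proof.* Let $\mathcal E$ be the set of paths with $\theta_n\in\lambda TK$. The path used to define $W$ has density $(\lambda T)^{-d}\,b\,\mathbf 1_{\mathcal E}/\mathrm{vol}(K)$. Therefore
$$\mathrm{vol}(K)\,m(M)=\int_{\mathcal E}\min\big(\hat P,\ M(\lambda T)^{-d}b\big)\,d\theta .$$
This is at most $1$, because $\hat P$ is a probability density.

Suppose that $M\ge\Lambda/\mathrm{vol}(K)$. By (3) and Lemma 9(b),
$$P(\theta)=(\lambda T)^{-d}\,q\big(\theta_n/(\lambda T)\big)\,b(\theta)\le M(\lambda T)^{-d}b(\theta).$$
So the integral is at least $\int_{\mathcal E}\min(\hat P,P)\ge P(\mathcal E)-d_{\mathrm{TV}}(P,\hat P)$. This is at least $1-2\delta$, by Lemmas 9(c) and 13. ∎

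It remains to choose the truncation level without knowing the volume. By (1), we have $(8d)^{-d}\le\mathrm{vol}(K)\le(8d)^d$. Let $\mathcal M$ be the set of powers of two in $[\Lambda(8d)^{-d},\,2\Lambda(8d)^d]$, so that $|\mathcal M|=O(d\log d)$. The full algorithm is as follows.

1. Apply the affine map of Lemma 8.
2. Generate $N_1$ samples from $\nu$ by rejection. Abort if this uses more than $100N_1e^{5\alpha d/2}$ uniform samples.
3. Compute $\hat a_0,\dots,\hat a_{n-1}$ as in Corollary 12.
4. Generate $N_2=\lceil\Lambda^2\delta^{-2}\log(200|\mathcal M|)\rceil$ independent copies of $W$. For each $M\in\mathcal M$, let $\hat m(M)$ be the empirical mean of $\min(W,M)$.
5. Let $M^*$ be the largest $M\in\mathcal M$ with $\hat m(M)\ge M/(4\Lambda)$, and abort if there is none. Output $1/\hat m(M^*)$, corrected for the determinant from Step 1.

*Proof of Theorem 7.* The bounds on samples and time follow from the choice of parameters. Each of Steps 1–3 fails with probability at most $1/100$; for Step 2 this is Markov's inequality. By Hoeffding's inequality, with probability at least $99/100$,
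$$|\hat m(M)-m(M)|\le\delta M/\Lambda\qquad\text{for all }M\in\mathcal M. \tag{4}$$
Assume that none of these four failures occurs.

Let $M_0$ be the element of $\mathcal M$ with $\Lambda\le M_0\,\mathrm{vol}(K)<2\Lambda$. By Lemma 14 and (4),
$$\hat m(M_0)\ge\Big(\frac{1-2\delta}2-\delta\Big)\frac{M_0}\Lambda\ge\frac{M_0}{4\Lambda}.$$
So $M^*$ exists and $M^*\ge M_0$. Lemma 14 then gives $1-2\delta\le\mathrm{vol}(K)\,m(M^*)\le1$.

On the other hand,
$$\frac{M^*}{4\Lambda}\le\hat m(M^*)\le\frac1{\mathrm{vol}(K)}+\frac{\delta M^*}\Lambda,$$
which gives $M^*/\Lambda\le8/\mathrm{vol}(K)$. Using (4) once more, we get
$$1-10\delta\le\mathrm{vol}(K)\,\hat m(M^*)\le1+8\delta.$$
Since $\delta=\epsilon/20$, the theorem follows. ∎

## 4 Warmup for the Proof of Lemma 10

Lemma 10 concerns posterior means, which are *ratios* of Gaussian convolutions. In this section we treat Gaussian convolutions themselves, in dual form. We show that a function that is orthogonal to all polynomials of low degree is almost erased by a small amount of noise. By duality, the Gaussian convolution of a bounded function is close to a polynomial.

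**Lemma 15.** *Let $Y$ have a $\beta$-strongly log-concave density $\rho$ on $\mathbb R^d$, with $\beta>0$, and let $k\ge1$. Let $\psi$ be a measurable function of at most polynomial growth, with $\mathbf E[\psi(Y)p(Y)]=0$ for all $p\in\mathcal P_{k-1}$. Then for every $s>0$,*
$$\mathbf E\big[\mathbf E[\psi(Y)\mid Y+\sqrt s\,G]^2\big]\le(1+\beta s)^{-k}\,\mathbf E[\psi(Y)^2].$$

*Proof.* For $t>0$, let $\vartheta_t=tY+\sqrt t\,G$, and define
$$F(t,\vartheta)=\int e^{\langle\vartheta,y\rangle-t|y|^2/2}\rho(y)\,dy,\qquad H(t,\vartheta)=\frac1{F(t,\vartheta)}\int\psi(y)\,e^{\langle\vartheta,y\rangle-t|y|^2/2}\rho(y)\,dy.$$
The density of $\vartheta_t$ is $\varphi_tF(t,\cdot)$, and $H(t,\vartheta_t)=\mathbf E[\psi(Y)\mid\vartheta_t]$. Put $Q(t)=\mathbf E[H(t,\vartheta_t)^2]$. Then $Q(t)\le\mathbf E[\psi(Y)^2]$ for all $t$, and we must bound $Q(1/s)$. We may assume that $\psi(Y)$ is not almost surely zero. Then $Q(t)>0$ for all $t>0$, by uniqueness of Laplace transforms.

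Let $A=\nabla^2\log F$, where derivatives are in $\vartheta$. This is the covariance of $Y$ given $\vartheta_t=\vartheta$, so $0\preceq A\preceq I/(\beta+t)$ by Theorem 4. In particular, the posterior mean $\nabla\log F$ is Lipschitz in $\vartheta$. Every derivative of $H$ is a polynomial in posterior expectations of functions of polynomial growth. So it grows at most polynomially in $\vartheta$, locally uniformly in $t$. Since $\vartheta_t$ has Gaussian tails, this justifies the differentiations and integrations by parts below.

*Step 1: a differential inequality.* Both $F$ and $FH$ are annihilated by $\partial_t+\Delta/2$. Let $\mathcal A=\partial_t+\Delta/2+\langle\nabla\log F,\nabla\rangle$. Then $\mathcal AH=0$, and
$$\frac d{dt}\mathbf E[u(t,\vartheta_t)]=\mathbf E[\mathcal Au(t,\vartheta_t)]$$
for smooth $u$ whose derivatives grow at most polynomially. Differentiating $\mathcal AH=0$ gives $\mathcal A\nabla H=-A\nabla H$. Hence
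$$Q'=\mathbf E|\nabla H|^2,\qquad Q''=\mathbf E|\nabla^2H|^2-2\,\mathbf E\langle A\nabla H,\nabla H\rangle. \tag{5}$$

For fixed $t$, let $\mathcal L=\Delta+\langle\nabla\log(\varphi_tF),\nabla\rangle$. This operator is symmetric with respect to the law of $\vartheta_t$. We have $-\nabla^2\log(\varphi_tF)=I/t-A$, so Bochner's formula reads
$$\mathbf E(\mathcal LH)^2=\mathbf E|\nabla^2H|^2+Q'/t-\mathbf E\langle A\nabla H,\nabla H\rangle. \tag{6}$$
Also $Q'=-\mathbf E[H\,\mathcal LH]$, so $(Q')^2\le Q\cdot\mathbf E(\mathcal LH)^2$ by Cauchy–Schwarz. Combining this with (5), (6) and the bound on $A$, we obtain
$$Q''\ge\frac{(Q')^2}Q-\Big(\frac1t+\frac1{\beta+t}\Big)Q'.$$
Equivalently, the function $t\mapsto t(\beta+t)\,Q'(t)/Q(t)$ is nondecreasing.

*Step 2: $Q(t)=O(t^k)$ as $t\to0$.* In this step, constants may depend on $d,k,\rho$ and $\psi$. Write $\vartheta=\sqrt t\,\xi$, and expand
$$r\mapsto\exp\big(r\langle\xi,y\rangle-r^2|y|^2/2\big)$$
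around $r=0$. The coefficient of $r^j$ is a polynomial in $y$ of degree at most $j$. So the terms with $j<k$ integrate to zero against $\psi\rho$.

For $r\le\sqrt t\le1$, the $k$-th derivative in $r$ is bounded in absolute value by $C(1+|\xi|)^k(1+|y|)^{2k}e^{\sqrt t|\xi||y|}$. We have $\sqrt t|\xi||y|\le\beta|y|^2/8+2t|\xi|^2/\beta$ and $\rho(y)\le Ce^{-\beta|y|^2/4}$. Taylor's theorem therefore gives
$$|FH|(t,\sqrt t\,\xi)\le Ct^{k/2}(1+|\xi|)^ke^{2t|\xi|^2/\beta}.$$
By Jensen's inequality, $F(t,\sqrt t\,\xi)\ge e^{-C(1+|\xi|)}$. Since
$$Q(t)=\int\frac{(FH)^2}F(t,\sqrt t\,\xi)\,\varphi_1(\xi)\,d\xi,$$
we get $Q(t)\le Ct^k$ for $t\le\min(1,\beta/16)$.

*Step 3: integration.* Suppose that the nondecreasing function of Step 1 had a limit smaller than $\beta k$ as $t\to0$. Then there would be $k'<k$ with $Q'/Q\le k'/t$ for small $t$. This would give $Q(t)\ge ct^{k'}$ near zero, contradicting Step 2. So for all $t>0$,
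$$\frac{Q'(t)}{Q(t)}\ge\frac{\beta k}{t(\beta+t)}.$$
Integrating from $1/s$ to $\infty$ yields $Q(1/s)\le(1+\beta s)^{-k}\,\mathbf E[\psi(Y)^2]$. ∎

## 5 Conclusions

We have shown that the volume of a convex body can be computed from random points in time $\exp(\tilde O(d^{3/4}))$, although learning the body needs exponentially many points. The same holds for the normalizing constant of a log-concave density with labelled samples.

The main open question is the optimal exponent in the running time. Our bound comes from two separate losses. Gaussian noise is added in all directions, even near flat parts of the boundary. The Gaussian reweighting is used only to make polynomial approximation effective. Removing the cost of the reweighting would lower the exponent to $2/3$. Can noise that is adapted to the boundary do better? And which other functionals of a convex body can be computed from random points in subexponential time?

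## References

- B. Axelrod, I. Diakonikolas, A. Sidiropoulos, A. Stewart, G. Valiant. A polynomial time algorithm for log-concave maximum likelihood via locally exponential families. *NeurIPS*, 2019.
- N. Baldin, M. Reiß. Unbiased estimation of the volume of a convex body. *Stochastic Process. Appl.*, 2016.
- P. Bizeul, B. Klartag. Distances between non-symmetric convex bodies: optimal bounds up to polylog. arXiv:2510.20511, 2025.
- H. J. Brascamp, E. H. Lieb. On extensions of the Brunn–Minkowski and Prékopa–Leindler theorems. *J. Funct. Anal.*, 1976.
- A. Carbery, J. Wright. Distributional and $L^q$ norm inequalities for polynomials over convex bodies in $\mathbb R^n$. *Math. Res. Lett.*, 2001.
- T. Carpenter, I. Diakonikolas, A. Sidiropoulos, A. Stewart. Near-optimal sample complexity bounds for maximum likelihood estimation of multivariate log-concave densities. *COLT*, 2018.
- S. Chatterjee, P. Diaconis, S. Holmes. Estimating the size of a set using cascading exclusion. arXiv:2508.05901, 2025.
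- S. Chen, S. Chewi, J. Li, Y. Li, A. Salim, A. Zhang. Sampling is as easy as learning the score. *ICLR*, 2023.
- S. Chen, V. Kontonis, K. Shah. Learning general Gaussian mixtures with efficient score matching. Preprint, 2024.
- I. Diakonikolas, D. M. Kane, A. Stewart. Learning multivariate log-concave distributions. *COLT*, 2017.
- M. Dyer, A. Frieze, R. Kannan. A random polynomial-time algorithm for approximating the volume of convex bodies. *J. ACM*, 1991.
- R. Eldan. A polynomial number of random points does not determine the volume of a convex body. *Discrete Comput. Geom.*, 2011.
- R. Eldan. Thin shell implies spectral gap up to polylog via a stochastic localization scheme. *Geom. Funct. Anal.*, 2013.
- M. Fradelizi, M. Madiman, L. Wang. Optimal concentration of information content for log-concave densities. *High Dimensional Probability VII*, 2016.
- K. Gatmiry, J. Kelner, H. Lee. Learning mixtures of Gaussians using diffusion models. Preprint, 2024.
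- A. E. Gelfand, D. K. Dey. Bayesian model choice: asymptotics and exact calculations. *J. R. Stat. Soc. B*, 1994.
- N. Goyal, L. Rademacher. Learning convex bodies is hard. *COLT*, 2009.
- R. Kannan, L. Lovász, M. Simonovits. Isoperimetric problems for convex bodies and a localization lemma. *Discrete Comput. Geom.*, 1995.
- A. K. H. Kim, R. J. Samworth. Global rates of convergence in log-concave density estimation. *Ann. Statist.*, 2016.
- B. Klartag. Logarithmic bounds for isoperimetry and slices of convex sets. *Ars Inveniendi Analytica*, 2023.
- B. Klartag, E. Putterman. Spectral monotonicity under Gaussian convolution. *Ann. Fac. Sci. Toulouse*, 2023.
- G. Kur, Y. Dagan, A. Rakhlin. Optimality of maximum likelihood for log-concave density estimation and bounded convex regression. arXiv:1903.05315, 2019.
- J. Lange, C. Marcussen, A. Vasilyan. Geometrically constrained learning I: agnostically learning adversarially robust classifiers. arXiv:2611.27852, 2026.
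- R. M. Neal. Annealed importance sampling. *Stat. Comput.*, 2001.
- P. Pivovarov. Volume thresholds for Gaussian and spherical random polytopes and their duals. *Studia Math.*, 2007.

## Appendix A: Proof of Lemma 10

We reduce Lemma 10 to Lemma 15. After a noisy observation of $Y$, the function $y\mapsto\mathbf E[g(U)\mid Y=y]$ is close to a polynomial of degree less than $J$ under the posterior. Lemma 15 shows that a function orthogonal to $\mathcal P_k$ has almost no posterior correlation with such polynomials. All estimates use Hilbert–Schmidt norms, so no factor of $d$ appears.

Let $\pi$ be a strongly log-concave probability measure. Its *Appell polynomials* are the symmetric tensors
$$\mathsf A_j^\pi(y)=\nabla_z^j\,\frac{e^{\langle z,y\rangle}}{\int e^{\langle z,w\rangle}\,d\pi(w)}\bigg|_{z=0}\qquad(j\ge0).$$
Their entries are polynomials in $y$ of degree at most $j$. Differentiating the generating function gives two standard identities. For $j\ge1$ and every symmetric $j$-tensor $S$,
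$$\mathbf E_\pi\mathsf A_j^\pi=0,\qquad\partial_{y_i}\langle\mathsf A_j^\pi,S\rangle=j\,\langle\mathsf A_{j-1}^\pi,S(e_i,\cdot)\rangle.$$
Consequently,
$$\mathbf E_\pi\big[\nabla^l\langle\mathsf A_j^\pi,S\rangle\big]=\begin{cases}j!\,S&\text{if }l=j,\\0&\text{otherwise.}\end{cases} \tag{7}$$

**Claim 16.** *Let $\pi$ be $(1/s)$-strongly log-concave.*

*(a) Let $u$ be smooth, with derivatives of at most polynomial growth. If $\mathbf E_\pi\nabla^lu=0$ for all $0\le l<j$, then $\mathbf E_\pi u^2\le s^j\,\mathbf E_\pi|\nabla^ju|^2$.*

*(b) For every $g\in L^2(\pi)$ and $j\ge0$, we have $|\mathbf E_\pi[g\,\mathsf A_j^\pi]|\le j!\,s^{j/2}\,\|g\|_{L^2(\pi)}$.*

*Proof.* For (a), apply Theorem 4 to every entry of $\nabla^lu$, for $l=0,\dots,j-1$.

For (b), apply (a) to $u=\langle\mathsf A_j^\pi,S\rangle$. By (7) its hypothesis holds, and $\nabla^ju$ is the constant $j!\,S$. Thus $\|u\|_{L^2(\pi)}\le j!\,s^{j/2}|S|$. The claim follows by Cauchy–Schwarz and duality. ∎

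**Claim 17.** *Let $U$ be log-concave and $U'=U+\sqrt s\,G$. Let $\pi_w$ be the law of $U$ given $U'=w$. For a measurable $g$ of at most polynomial growth, the function $m(w)=\mathbf E_{\pi_w}g$ is smooth, and*
$$\nabla^jm(w)=s^{-j}\,\mathbf E_{\pi_w}[g\,\mathsf A_j^{\pi_w}],\qquad|\nabla^jm(w)|\le j!\,s^{-j/2}\,\|g\|_{L^2(\pi_w)}.$$

*Proof.* The measure $\pi_{w+sz}$ is $\pi_w$ reweighted by $e^{\langle z,\cdot\rangle}$ and normalized. Differentiating $m(w+sz)$ at $z=0$ gives the identity. Since $\pi_w$ is $(1/s)$-strongly log-concave, the bound follows from Claim 16(b). ∎

We can now prove Lemma 10. Let $f(y)=\mathbf E[g(U)\mid Y=y]$. By Claim 17,
$$|\nabla^jf|\le j!\,v^{-j/2}\qquad\text{everywhere, for all }j\ge0. \tag{8}$$
Let $p$ be the orthogonal projection of $f$ onto $\mathcal P_k$ in $L^2$ of the law of $Y$. Put $\psi=f-p$ and $\|\psi\|^2=\mathbf E[\psi(Y)^2]$. Then $\psi$ has polynomial growth, it is orthogonal to $\mathcal P_k$, and $\|\psi\|^2=\mathbf E[\psi(Y)f(Y)]$.

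Set $s=v/(4e^2J^2)$. With independent standard Gaussian vectors $G_1,G_2$, define
$$Y_1=Y+\sqrt s\,G_1,\qquad Y_2=Y_1+\sqrt s\,G_2,\qquad m_i(Y_i)=\mathbf E[\psi(Y)\mid Y_i]\quad(i=1,2).$$
The function $m_1$ has at most polynomial growth. By the Markov property, $m_2(Y_2)=\mathbf E[m_1(Y_1)\mid Y_2]$.

The vector $Y$ is $\beta$-strongly log-concave with $\beta=\alpha/(1+\alpha v)$. We have $\beta s\le1$ and
$$k\beta s\ge\frac{120J}{4e^2}\ge4J.$$
Since $\log(1+x)\ge x/2$ on $[0,1]$, Lemma 15 gives
$$\mathbf E[m_1(Y_1)^2]^{1/2}\le e^{-k\beta s/4}\,\|\psi\|\le e^{-J}\|\psi\|. \tag{9}$$

Now condition on $Y_2=w$, and let $\pi$ be the conditional law of $Y$. It is $1/(2s)$-strongly log-concave. Define the polynomial
$$u=\sum_{j=0}^{J-1}\frac1{j!}\big\langle\mathsf A_j^\pi,\ \mathbf E_\pi\nabla^jf\big\rangle.$$
By (7), we have $\mathbf E_\pi\nabla^l(f-u)=0$ for all $l<J$. Also $\nabla^Ju=0$. So Claim 16(a) and (8) give
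$$\|f-u\|_{L^2(\pi)}\le J!\,(2s/v)^{J/2}\le J!\,(eJ)^{-J}\le e^{-J}. \tag{10}$$

Next we use Claim 17 twice. For the pair $(Y,Y_2)$, it gives $\mathbf E_\pi[\psi\,\mathsf A_j^\pi]=(2s)^j\nabla^jm_2(w)$. For the pair $(Y_1,Y_2)$ and the function $m_1$, it gives
$$|\nabla^jm_2(w)|\le j!\,s^{-j/2}\,\omega(w),\qquad\text{where }\omega(w)^2=\mathbf E[m_1(Y_1)^2\mid Y_2=w].$$
Combining these with (8), and using $2\sqrt{s/v}=1/(eJ)$, we obtain
$$|\mathbf E_\pi[\psi u]|\le\omega(w)\sum_{j=0}^{J-1}j!\,\big(2\sqrt{s/v}\big)^j\le\omega(w)\sum_{j\ge0}e^{-j}\le2\,\omega(w). \tag{11}$$

By (10) and (11),
$$\mathbf E_\pi[\psi f]\le2\,\omega(w)+e^{-J}\|\psi\|_{L^2(\pi)}.$$
Average over $w$, and apply Jensen's inequality and (9). This gives $\|\psi\|^2\le3e^{-J}\|\psi\|$. Hence $\|\psi\|^2\le9e^{-2J}$, which proves Lemma 10. ∎

## Appendix B: Deferred Proofs

### B.1 Proof of Lemma 8

Let $\mu$ and $\Sigma$ be the mean and covariance of the uniform distribution on the original body $K$. Then $K_0=\Sigma^{-1/2}(K-\mu)$ is isotropic. The algorithm computes the empirical mean $\hat\mu$ and empirical covariance $\hat\Sigma$ of $n_0$ samples. It uses the map $x\mapsto\hat\Gamma(x-\hat\mu)$, where $\hat\Gamma^{\top}\hat\Gamma=\hat\Sigma^{-1}$ is a Cholesky factorization.

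For the analysis, pass to the coordinates of $K_0$. There the samples have norm at most $d+1$, by Theorem 5(a). Let $z$ be their mean and $S$ their second moment matrix. Then $\mathbf E|z|^2=d/n_0$ and $\mathbf E|S-I|^2\le(d+1)^4/n_0$. For a suitable $n_0=O(d^4)$, Markov's inequality gives $|z|\le1/2$ and $|S-I|\le1/2$ with probability at least $99/100$. Assume that this holds.

The image of $K$ is $K'=D(K_0-z)$, where $D=\hat\Gamma\Sigma^{1/2}$. Since $D^{\top}D=(S-zz^{\top})^{-1}$, the singular values of $D$ lie in $[1/2,2]$. As $B(1)\subseteq K_0$, we have $K_0/2+z\subseteq K_0$. Therefore
$$B(1/4)\subseteq DK_0/2\subseteq K'\subseteq B(2d+3)\subseteq B(4d).$$
The mean of $|x|^2$ over $K'$ is at most $4(d+1/4)\le5d$.

Finally, $2G$ is distributed as $D^{-1}G$ plus an independent centered Gaussian vector. By Jensen's inequality and Theorem 5(b),
$$\mathbf E\|G\|_{K'}\le2\,\mathbf E\|D^{-1}G\|_{K_0}\le4\,\mathbf E\|G\|_{K_0}\le C_0\log d. \qquad ∎$$

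### B.2 Proof of Lemma 11

Let $D=\dim\mathcal P_k\le(d+1)^k$ and $\Gamma=(Ck)^{4k}$. Let $\phi=(\phi_1,\dots,\phi_D)$ be an orthonormal basis of $\mathcal P_k$ for the law of $Y$. This basis is used only in the analysis. Let $p^*$ be the orthogonal projection of $a$ onto $\mathcal P_k^d$, and put $r=U-p^*(Y)$. Then $\mathbf E[r_i\,\phi(Y)]=0$ for each coordinate $i$. By Theorem 6, $\|\phi_l\|_4\le\Gamma^{1/4}$ and $\|r_i\|_4\le2R\,\Gamma^{1/4}$.

Let $\hat S$ be the empirical mean of $\phi(Y)\phi(Y)^{\top}$, and let $\xi_i$ be the empirical mean of $r_i\,\phi(Y)$. Then
$$\mathbf E|\hat S-I|^2\le\frac{D^2\Gamma}{N_1},\qquad\mathbf E|\xi_i|^2\le\frac{4D\Gamma R^2}{N_1}.$$
If $|\hat S-I|\le1/2$, the coefficient vector of $\hat a_i-p_i^*$ is $\hat S^{-1}\xi_i$. In that case the squared $L^2$ distance between $\hat a$ and $p^*$ is at most $4\sum_i|\xi_i|^2$. By Markov's inequality, this squared distance is at most $\tau'$, except with probability
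$$\frac{4D^2\Gamma}{N_1}+\frac{16\,dD\Gamma R^2}{N_1\tau'}\le\tau.$$
The lemma follows from Pythagoras' theorem. ∎

### B.3 Proof of Corollary 3

Let $X\sim f$. We use the bounds $\mathbf E[V(X)]\le\min V+d$ and $\mathbf{Var}[V(X)]\le d$ (see Fradelizi, Madiman and Wang, 2016). For real $s$, let $K_s=\{V\le s\}$ and
$$\gamma(s)=\mathbf E\big[e^{V(X)-s}\,\mathbf 1_{K_s}(X)\big]=e^{-s}\,\mathrm{vol}(K_s)/\mathcal Z.$$
The function $\gamma$ is the density of $S=V(X)+E$, where $E$ is an independent standard exponential variable.

Draw one such $S$. The variable $S-\min V$ is nonnegative and has mean at most $d+1$. So with probability at least $99/100$, $S$ lies in a fixed interval of length $100(d+1)$. It follows that $\gamma(S)\ge10^{-4}/(d+1)$ with probability at least $98/100$. In that case $K_S$ is a convex body.

Now accept each fresh sample $X_i$ with probability $e^{V(X_i)-S}\mathbf 1_{K_S}(X_i)$. The accepted points are uniform on $K_S$, and the acceptance probability is $\gamma(S)$. We can therefore run the algorithm of Theorem 7 on $K_S$ with accuracy $\epsilon/10$, at the cost of a factor $O(d)$ in time.

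With $O(d/\epsilon^2)$ further samples, we estimate $\gamma(S)$ to relative error $\epsilon/10$ and $\mathbf E[V(X)]$ to additive error $\epsilon/10$. The constants can be chosen so that the total failure probability is below $1/10$. Finally,
$$\log\mathcal Z=\log\mathrm{vol}(K_S)-S-\log\gamma(S),$$
and the entropy of $f$ equals $\mathbf E[V(X)]+\log\mathcal Z$. Both are thus determined within additive error $\epsilon$. ∎
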